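\documentclass[reqno,10pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\bbR}{\mathbb R}\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\lambda}\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ran}{ran}\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
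\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Floquet Theory for Ergodic Operator-Valued Potentials]{Floquet Theory for Ergodic Schr\"odinger Operators with Unbounded Operator-Valued Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study self-adjoint realizations $H_\om$ of $-(d^2/dx^2)I_{\cH}+V_\om(x)$ in $L^2(\bbR;dx;\cH)$, where $V_\om$ is an ergodic family of unbounded operators in a Hilbert space $\cH$ and the density of states per unit length is locally finite. Examples are waveguides in any dimension and half-plane operators at energies in a bulk gap. These operators have no transfer matrices.

We prove that at almost every energy they have the structure known from periodic media. The solutions of subexponential growth form a finite-dimensional space. Its dimension equals the multiplicity of the absolutely continuous spectrum and the number of vanishing Lyapunov exponents. Each nonzero solution in this space has a finite, positive mean square. The space splits into right-moving and left-moving waves, and the outgoing Green's function equals a right-moving wave at $+\infty$ and a left-moving wave at $-\infty$, up to exponentially small errors. As a consequence, almost every local perturbation of $H_\om$ has no singular continuous spectrum, and its eigenfunctions, including the embedded ones, decay exponentially.
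\end{abstract}

\maketitle

{\scriptsize\tableofcontents}

\section{Introduction}\label{s1}

This paper concerns the spectral theory of differential expressions
\begin{equation}\label{1.1}
\tau_\om=-(d^2/dx^2)I_{\cH}+V_\om(x),\quad x\in\bbR,
\end{equation}
whose potential is an ergodic process of unbounded operators in a complex, separable Hilbert space $\cH$. In the model case, $A\ge0$ has compact resolvent in $\cH$ and
\begin{equation}\label{1.2}
c_1A-c_2I_{\cH}\le V_\om(x)\le c_2(A+I_{\cH}),\quad c_1,c_2>0,
\end{equation}
in the sense of forms. The dependence on $x$ need only be measurable. Taking for $A$ the Dirichlet Laplacian of a bounded open set $Y\subset\bbR^{d-1}$, one obtains the operators $-\Delta+V_\om$ in the waveguide $\bbR\times Y$.

For bounded operator-valued potentials, Gesztesy, Naboko, Weikard, and Zinchenko \cite{GNWZ19} showed that a Donoghue-type $m$-function encodes the whole spectrum, multiplicities included. They named unbounded potentials and multi-dimensional Schr\"odinger operators as the goal of their program; see also \cite{BR16} for Dirichlet-to-Neumann maps. To use such an encoding one must be able to determine the boundary values of the $m$-function from the differential equation at real energies. We solve this problem for ergodic potentials.

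For $\dim(\cH)=1$ the solution is Kotani's theory \cite{Ko84}, complemented by the eigenfunction construction of Deift and Simon \cite{DS83}. For $\dim(\cH)<\infty$, Kotani and Simon \cite{KS88} proved that the absolutely continuous multiplicity equals the number of vanishing Lyapunov exponents (see \cite{SS10} for Dirac operators), and that the operator is reflectionless where all exponents vanish. Ge, Jitomirskaya, and You \cite{GJY26} recently obtained a partial reflectionless property for analytic one-frequency operators with two-dimensional center, and a Kotani theory for certain operators of infinite range; see also \cite{LWYZ26}. All these works rest on finite-dimensional cocycles. Under \eqref{1.2} the Cauchy problem is ill-posed, and even its uniqueness can fail \cite{Mi74}. The lack of one-dimensional tools for continuum strips is discussed in \cite{Bo23}, \cite{BS07}. For partial differential operators, Kiselev and Last \cite{KL00} showed that absolutely continuous spectrum follows from solutions whose squared $L^2$-norm grows at most linearly. As far as we know, a full description of the solutions and the Green's function has been available only in periodic waveguides and their local perturbations (cf.\ \cite{FJ16}, \cite{Ku93}).

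To state our results, let $\cS_\om(\la)$ be the space of solutions of $\tau_\om u=\la u$ such that $e^{-\ve|x|}u\in L^2(\bbR;dx;\cH)$ for all $\ve>0$. For a.e.\ $\la\in\bbR$ there are nonrandom integers $j_\pm(\la)\ge0$, the numbers of vanishing Lyapunov exponents at $\pm\infty$, for which the following holds almost surely. First,
\begin{equation}\label{1.3}
m_{ac}(\la)=\dim(\cS_\om(\la))=j_+(\la)+j_-(\la),
\end{equation}
where $m_{ac}$ is the multiplicity of the absolutely continuous spectrum (Theorem \ref{t4.1}). Second, subexponential growth improves to boundedness in the mean: every $u\in\cS_\om(\la)\setminus\{0\}$ satisfies (Theorem \ref{t4.2})
\begin{equation}\label{1.4}
\lim_{N\to\infty}\frac1N\int_0^Ndx\,\|u(x)\|_{\cH}^2
=\lim_{N\to\infty}\frac1N\int_{-N}^0dx\,\|u(x)\|_{\cH}^2\in(0,\infty).
\end{equation}
Third, there are complementary projections $P_\pm$ of rank $j_\pm(\la)$ in $\cS_\om(\la)$ such that, for all compactly supported $f\in L^2(\bbR;dx;\cH)$,
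\begin{equation}\label{1.5}
(H_\om-\la\mp i0)^{-1}f=\pm2i\big[\one_{(0,\infty)}P_\pm u_f+\one_{(-\infty,0)}P_\mp u_f\big]+r_\pm .
\end{equation}
Here $u_f=\Im\big((H_\om-\la-i0)^{-1}\big)f$, and $r_\pm$ decay exponentially (Theorem \ref{t5.1}). Thus the waves that are outgoing at one end are precisely those that are incoming at the other. This is the reflectionless property, valid for any number of vanishing exponents. Fourth, if $W\ge0$ is a local perturbation with cyclic range, then for a.e.\ $t\in\bbR$ the operator $H_\om+tW$ has no singular continuous spectrum, and its eigenfunctions decay exponentially (Theorem \ref{t6.1}).

\begin{remark}\label{r1.1}
Only two properties of $H_\om$ are used besides ergodicity: locality in $x$, and a locally finite density of states per unit length. The results therefore also apply to magnetic operators, and to unbounded cross-sections at energies in a bulk gap. The second property cannot be dropped (Remark \ref{r6.5}). In particular, the bulk spectrum of operators that are ergodic in all directions of $\bbR^d$, $d\ge2$, is not covered.\hfill$\diamond$
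\end{remark}

The proof uses neither a Thouless formula nor unique continuation. We transport the \emph{sources} of Weyl--Titchmarsh solutions from one point to the next, which gives a cocycle of bounded, noninvertible operators. If $j$ of its exponents vanish, subadditivity prevents its $j$th singular value from tending to zero in measure. On the other hand, a lemma of Riemann--Lebesgue type shows that the cocycle does tend to zero in measure on all sources that do not couple to the absolutely continuous spectrum. Comparing these two facts yields \eqref{1.3}.

The paper is arranged as follows. Section \ref{s2} treats boundary values of resolvents, and Section \ref{s3} constructs the cocycle. The principal Sections \ref{s4} and \ref{s5} prove \eqref{1.3}--\eqref{1.5}. Section \ref{s6} deals with local perturbations and verifies our hypothesis for \eqref{1.1}, for waveguides, and for edges. Appendix \ref{sA} contains two classical arguments in the form we need.

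As for notation, inner products are linear in the second entry. We write $\cB_2$ for the Hilbert--Schmidt class, $\|\cdot\|_2$ for its norm, and $s_k(\cdot)$ for the singular values of a bounded operator, defined by the min-max principle. Thus $\|{\wedge^k}S\|=s_1(S)\cdots s_k(S)$. Lebesgue measure is denoted by $|\cdot|$, and $c$ is a positive constant that may change from line to line.

\section{Some Facts on Boundary Values of Sandwiched Resolvents}\label{s2}

In this section $H$ is any self-adjoint operator in a separable Hilbert space, with resolvent $R(z)=(H-z)^{-1}$ and spectral measure $E=E_{ac}+E_s$. We recall the following known facts. For item $(i)$ see \cite{BE67}, \cite{Na90}, and \cite[Sect.~3, App.~C]{AENSS06}; for item $(ii)$ see \cite{MM04}, \cite{Ya92}.

\begin{theorem}\label{t2.1}
Let $K,B\in\cB_2$.\\
$(i)$ The limits $KR(\la\pm i0)B$ exist in $\cB_2$ for a.e.\ $\la$. With an absolute constant $C_0$,
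\begin{equation}\label{2.1}
\big|\{\la\in\bbR\mid\|KR(\la\pm i0)B\|_2>t\}\big|\le C_0t^{-1}\|K\|_2\|B\|_2,\quad t>0.
\end{equation}
$(ii)$ The operators $D(\la)=\Im(B^*R(\la+i0)B)\ge0$ satisfy $\int_\Delta d\la\,D(\la)=\pi B^*E_{ac}(\Delta)B$ for Borel sets $\Delta$. Moreover, $\rank(D(\cdot))$ is the multiplicity function of the absolutely continuous part of $H$ in the reducing subspace generated by $\ran(B)$.
\end{theorem}

Integrating \eqref{2.1} gives
\begin{equation}\label{2.2}
\int_\bbR\frac{d\la}{1+\la^2}\,\|KR(\la\pm i0)B\|_2^{1/2}\le c\,\big(\|K\|_2\|B\|_2\big)^{1/2}.
\end{equation}
The next lemma is our main analytic tool.

\begin{lemma}\label{l2.2}
Let $B\in\cB_2$, and let $J$ be a compact interval on which $D(\la)$ has finite rank a.e. Let $\Pi(\la)$ be the orthogonal projection onto $\ker(D(\la))$. If $\|K_n\|_2\le1$ and $K_n\to0$ strongly, then $\|K_nR(\la+i0)B\,\Pi(\la)\|\to0$ in measure on $J$.
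\end{lemma}

\begin{proof}
Fix $\delta,\ve>0$. The function $I-\Pi(\cdot)$ is measurable, with values in the norm separable set of finite-rank projections. Hence there are a partition of $J$ into finitely many intervals $J_k$ and orthogonal projections $\Pi_k$ such that
\begin{equation}\label{2.3}
\sum_k\int_{J_k}d\la\,\|\Pi(\la)-\Pi_k\|\,[1+\tr(D(\la))]\le\ve^2 .
\end{equation}
Choose a compact set $F\subset J$ with $|F|=0$ and $\|E_s(J\setminus F)B\|_2\le\ve$. Since $D(\la)\Pi_k=D(\la)(\Pi_k-\Pi(\la))$, one has
\begin{equation}\label{2.4}
\sum_k\|E(J_k\setminus F)B\Pi_k\|_2^2\le\ve^2+\frac1\pi\sum_k\int_{J_k}d\la\,\tr(D(\la)\Pi_k)\le2\ve^2 .
\end{equation}
For a.e.\ $\la\notin F$ in the interior of $J_k$, write
\begin{align*}
K_nR(\la+i0)B\,\Pi(\la)&=K_nR(\la+i0)B\,[\Pi(\la)-\Pi_k]\\
&\quad+K_nE(J_k)R(\la+i0)E(J_k\setminus F)B\Pi_k\\
&\quad+K_nR(\la)E\big((\bbR\setminus J_k)\cup F\big)B\Pi_k .
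\end{align*}
By \eqref{2.3} and \eqref{2.1}, the norm of the first term exceeds $\delta$ on a subset of $J$ of measure at most $\ve+C_0\|B\|_2\ve/\delta$. For the second term, \eqref{2.1}, Cauchy's inequality, and \eqref{2.4} bound the corresponding measure by
\[
C_0\delta^{-1}\sum_k\|K_nE(J_k)\|_2\|E(J_k\setminus F)B\Pi_k\|_2\le2^{1/2}C_0\ve/\delta .
\]
The third term is $K_n$ times a fixed compact operator, so it tends to zero in norm for each such $\la$. Now let $n\to\infty$ and then $\ve\downarrow0$.
\end{proof}

\section{The Weyl--Titchmarsh Cocycle and Its Lyapunov Exponents}\label{s3}

Let $\cK=L^2(\bbR;dx;\cH)$ and $(Uu)(x)=u(x+1)$. Fix $a>0$ and a smooth function $\chi\colon\bbR\to[0,1]$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For $n\in\bbZ$ put
\[
\rho_n(x)=e^{-a|x-n|},\quad\chi_n^+(x)=\chi(x-n),\quad\chi_n^-=1-\chi_n^+ .
\]
The space of sources $\cF=\rho_n\cK$ does not depend on $n$. We also use $(\cdot\,,\cdot)$ for the integral pairing of $\cF$ with $\rho_0^{-1}\cK$.

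\begin{hypothesis}\label{h3.1}
Let $T$ be an invertible, measure preserving, ergodic map of a probability space $(\Omega,\bbP)$, and let $\Lambda\subseteq\bbR$ be an open interval.\\
$(i)$ $H_\om$, $\om\in\Omega$, is a measurable family of self-adjoint operators in $\cK$, and $H_{T\om}=UH_\om U^*$.\\
$(ii)$ Multiplication by $\chi$ preserves $\dom(H_\om)$, and with $c$ independent of $\om$,
\[
\|\rho_0^{-1}[H_\om,\chi]u\|\le c\,(\|\rho_0u\|+\|\rho_0H_\om u\|),\quad u\in\dom(H_\om).
\]
$(iii)$ $\bbE\tr\big(\one_{[0,1]}E_{H_\om}(J)\one_{[0,1]}\big)<\infty$ for all compact $J\subset\Lambda$.
\end{hypothesis}

We usually suppress $\om$ and $\la$. Unless stated otherwise, ``a.e.'' refers to $d\la\times\bbP$ on $\Lambda\times\Omega$. By covariance, the operators $C_n=\rho_n^{-1}[H,\chi_n^+]$ satisfy
\begin{equation}\label{3.1}
\|C_nu\|\le c\,(\|\rho_nu\|+\|\rho_nHu\|),\quad u\in\dom(H),\ n\in\bbZ .
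\end{equation}
With $\theta_n=1-\chi_n^+-\chi_{-n}^-$ one has $H\theta_nu=\theta_nHu+\rho_{-n}C_{-n}u-\rho_nC_nu$. Hence the set $\cD_0$ of compactly supported elements of $\dom(H)$ is a core for $H$, and $H\cD_0\subset\cF$.

\begin{definition}\label{d3.2}
$\cS=\cS_\om(\la)$ is the space of all $u$ such that $e^{-\ve|x|}u\in\cK$ for every $\ve>0$ and $(u,(H-\la)\phi)=0$ for every $\phi\in\cD_0$. A function $v$ \emph{decays exponentially at $\pm\infty$} if $e^{\ve|x|}v\in L^2((0,\pm\infty);dx;\cH)$ for some $\ve>0$.
\end{definition}

In place of the Donoghue-type function of \cite{GNWZ19} we use the Nevanlinna--Herglotz functions $\Gamma_n(z)=\rho_nR(z)\rho_n$. The density of $\ran(\rho_n)$ takes over the role of complete non-self-adjointness. For $\pm(m-n)>0$ and $z\in\bbC\setminus\bbR$, define
\begin{equation}\label{3.2}
\Phi_{m,n}(z)=\rho_m^{-1}(H-z)\chi_m^\pm R(z)\rho_n=\rho_m^{-1}\chi_m^\pm\rho_n\pm C_mR(z)\rho_n .
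\end{equation}
The first term on the right has norm at most $e^{2a-a|m-n|}$. Formula \eqref{3.2} is a version of the geometric resolvent identity,
\begin{equation}\label{3.3}
\chi_m^\pm R(z)\rho_n=R(z)\rho_m\Phi_{m,n}(z).
\end{equation}
So $\Phi_{m,n}$ replaces a source near $n$ by a source near $m$ that produces the same solution beyond $m$. As $\chi_\ell^\pm\chi_m^\pm=\chi_\ell^\pm$ for $\pm(\ell-m)>0$, one obtains
\begin{equation}\label{3.4}
\Phi_{\ell,m}\Phi_{m,n}=\Phi_{\ell,n},\qquad U^k\Phi_{m+k,n+k}(\om)U^{-k}=\Phi_{m,n}(T^k\om),
\end{equation}
where $\ell>m>n$ or $\ell<m<n$.

\begin{lemma}\label{l3.3}
Assume Hypothesis \ref{h3.1}. Then $\rho_mR(z)\rho_n$ and $C_mR(z)\rho_n$ have norm limits at $z=\la\pm i0$ a.e. Abbreviate
\[
\Gamma_n=\Gamma_n(\la+i0),\quad D_n=\Im(\Gamma_n),\quad\Phi_n=\Phi_{n,0}(\la+i0).
\]
Let $J\subset\Lambda$ be a compact interval, and let $\varphi\in C_0^\infty(\Lambda)$ satisfy $0\le\varphi\le1$ and $\varphi=1$ near $J$. Put $K_n=C_n\varphi(H)$ and $B=\varphi(H)\rho_0$. Then $B\in\cB_2$ a.s., $\sup_n\bbE\|K_n\|_2^2<\infty$, $K_n\to0$ strongly as $|n|\to\infty$, and
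\begin{equation}\label{3.5}
\Phi_n=\operatorname{sgn}(n)K_nR(\la+i0)B+\cE_n,\qquad\lim_{|n|\to\infty}\,\sup_{J\times\Omega}\|\cE_n\|=0 .
\end{equation}
Moreover,
\begin{equation}\label{3.6}
\sup_{n\ne0}\int_Jd\la\;\bbE\big[\log^+\|\Phi_n\|+\log^+\|\Gamma_0\|+\tr(D_0)\big]<\infty .
\end{equation}
\end{lemma}

\begin{proof}
By Hypothesis \ref{h3.1}\,$(iii)$ and covariance, $\kappa(\om)=\|\rho_0E(\supp\varphi)\|_2$ lies in $L^2(\Omega)$. One has $\|B\|_2\le\kappa(\om)$, and \eqref{3.1} gives both $\|K_n\|_2\le c\,\kappa(T^n\om)$ and the strong convergence. Now split
\begin{equation}\label{3.7}
R(z)=\varphi(H)R(z)\varphi(H)+g_z(H),\qquad g_z(t)=\frac{1-\varphi(t)^2}{t-z}.
\end{equation}
For $z$ near $J$, the functions $g_z(t)$ and $tg_z(t)$ depend continuously on $z$ in $C(\bbR\cup\{\infty\})$. The existence of the limits and \eqref{3.6} thus follow from Theorem \ref{t2.1}, \eqref{2.2}, and \eqref{3.1}.

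By \eqref{3.1} and compactness of $J$, relation \eqref{3.5} follows once we show that $\|\rho_nh(H)\rho_0\|\to0$, uniformly in $\om$, for each $h\in C(\bbR\cup\{\infty\})$. Let $n\ge3$, $N=\lfloor n/3\rfloor$, and $\eta=N^{-1}\sum_{k=N}^{2N-1}\chi_k^+$. Since $\sum_k\rho_k^2$ is bounded,
\[
\|[H,\eta]u\|^2\le cN^{-2}\sum_k\|C_ku\|^2\le cN^{-2}(\|u\|^2+\|Hu\|^2).
\]
Thus $\|[R(\pm i),\eta]\|\le c/N$, and $\|[h(H),\eta]\|\to0$ by the Stone--Weierstrass theorem. It remains to note that $\eta\rho_0$ and $\rho_n(1-\eta)$ are bounded by $e^{-aN}$. The case $n\to-\infty$ is symmetric.
\end{proof}

By \eqref{3.7}, $D_0$ coincides a.e.\ on $J$ with the operator $D$ of Theorem \ref{t2.1}. Since $\rho_0$ has dense range,
\begin{equation}\label{3.8}
m_{ac}(\la)=\rank(D_0)\quad\text{a.e.}
\end{equation}
For $f\in\cF$ we introduce
\[
R^\pm f=\rho_0^{-1}\lim_{\ve\downarrow0}\rho_0R(\la\pm i\ve)f,\qquad u_f=(2i)^{-1}(R^+f-R^-f).
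\]
Then $\rho_nu_f=D_n\rho_n^{-1}f$. As $H\cD_0\subset\cF$, one also has
\begin{equation}\label{3.9}
(R^\pm f,(H-\la)\phi)=(f,\phi),\quad\phi\in\cD_0 .
\end{equation}

\begin{lemma}\label{l3.4}
Assume Hypothesis \ref{h3.1}. For a.e.\ $\la\in\Lambda$ the following holds a.s.\\
$(i)$ The Lyapunov exponents $\gamma_k^\pm(\la)=-\lim_{n\to\infty}n^{-1}\log s_k(\Phi_{\pm n})\in[0,\infty]$ exist and are nonrandom. The numbers $j_\pm(\la)=\#\{k\mid\gamma_k^\pm(\la)=0\}$ are finite.\\
$(ii)$ For large $n$ the spectral projections $Q_{\pm,n}$ of $|\Phi_{\pm n}|$ for its $j_\pm$ largest singular values are well defined. They converge in norm to projections $Q_\pm$ of rank $j_\pm$, and $\|\Phi_{\pm n}(I-Q_\pm)\|\to0$ exponentially.\\
$(iii)$ For $g\in\cK$, one has $e^{-\ve|x|}R^+\rho_0g\in\cK$ for all $\ve>0$. If $Q_\pm g=0$, then $R^+\rho_0g$ decays exponentially at $\pm\infty$.\\
$(iv)$ The subspace $\cV=\ker(Q_+)\cap\ker(Q_-)$ has codimension $j_++j_-$.
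\end{lemma}

\begin{proof}
By \eqref{3.4}, \eqref{3.6}, and Kingman's subadditive ergodic theorem applied to $\log\|{\wedge^k}\Phi_{\pm n}\|$, the exponents exist, are nonrandom, and satisfy
\begin{equation}\label{3.10}
\gamma_1^\pm+\dots+\gamma_k^\pm=-\inf_{n\ge1}n^{-1}\,\bbE\log\|{\wedge^k}\Phi_{\pm n}\| .
\end{equation}
Fatou's lemma and \eqref{3.6} give $\liminf_n\bbE\log^+\|\Phi_{\pm n}\|<\infty$ for a.e.\ $\la$, so $\gamma_1^\pm\ge0$. Fix $n$ with $\|\cE_{\pm n}\|\le1/2$. By \eqref{3.5}, $k^{-1}\log\|{\wedge^k}\Phi_{\pm n}\|$ decreases to a limit $\le-\log2$ as $k\to\infty$. By monotone convergence, \eqref{3.10} is positive for large $k$. This proves $(i)$.

By \eqref{3.4}, \eqref{3.6}, and the Borel--Cantelli lemma, the norms of $\Phi_{n\pm1,n}(\la+i0)$ and $\Gamma_n$ are at most $e^{o(|n|)}$. Item $(ii)$ now follows from Lemma \ref{lA.1}. Item $(iii)$ follows from \eqref{3.3}, which gives $\|\rho_n\chi_n^\pm R^+\rho_0g\|\le\|\Gamma_n\|\|\Phi_ng\|$ for $\pm n>0$.

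For $(iv)$, put $\Psi_\pm(z)=\rho_0^{-1}(H-z)\chi_0^\pm R(z)\rho_0=\chi_0^\pm\pm C_0R(z)\rho_0$. Then $\Psi_++\Psi_-=I$. Since $\chi^\pm_{\pm n}\chi_0^\mp=0$ for $n\ge1$, also $\Phi_{\pm n,0}\Psi_\mp=0$. At $z=\la+i0$ this yields $Q_\pm\Psi_\mp=0$. Hence $\ker(Q_+)+\ker(Q_-)=\cK$, and the codimensions add.
\end{proof}

\section{Subexponential Solutions and the Absolutely Continuous Spectrum}\label{s4}

\begin{theorem}\label{t4.1}
Assume Hypothesis \ref{h3.1}. Then a.e.\ on $\Lambda\times\Omega$,
\[
\cS_\om(\la)=\{u_f\mid f\in\cF\},\qquad m_{ac}(\la)=\dim(\cS_\om(\la))=j_+(\la)+j_-(\la).
\]
Moreover, if $f\in\cF$ and $\Im(f,R^+f)=0$, then $R^+f$ decays exponentially at both ends.
\end{theorem}

\begin{proof}
We will establish the inclusions
\begin{equation}\label{4.1}
\ran(D_0)\subseteq\rho_0\cS\subseteq\cV^\perp\subseteq\ker(D_0)^\perp .
\end{equation}
Since $\dim(\cV^\perp)=j_++j_-<\infty$, they are then equalities, and the theorem follows from \eqref{3.8} and Lemma \ref{l3.4}\,$(iii)$.

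For $f\in\cF$ and $g_n=\rho_n^{-1}f$ one has $\rho_nu_f=D_ng_n$ and $(f,u_f)=(g_n,D_ng_n)$. Therefore
\begin{equation}\label{4.2}
\|\rho_nu_f\|^2\le\|D_0(T^n\om)\|\,(f,u_f).
\end{equation}
By \eqref{3.6} the right-hand side is $o(|n|)$. Together with \eqref{3.9} this shows that $u_f\in\cS$, which is the first inclusion.

Next, let $u\in\cS$, $g\in\cK$, and $\phi=\theta_nR(z)\rho_0g\in\cD_0$. By \eqref{3.2},
\[
(H-\la)\phi=\rho_0g-\rho_n\Phi_{n,0}(z)g-\rho_{-n}\Phi_{-n,0}(z)g+(z-\la)\phi .
\]
Pairing with $u$ and letting $z\to\la+i0$, one obtains
\[
(\rho_0u,g)=(\rho_nu,\Phi_ng)+(\rho_{-n}u,\Phi_{-n}g).
\]
Here $\|\rho_{\pm n}u\|\le e^{o(n)}$. If $g\in\cV$, the right-hand side tends to zero by Lemma \ref{l3.4}\,$(ii)$. This is the second inclusion. In particular, $D_0$ has finite rank.

For the last inclusion, let $\Pi$ be the orthogonal projection onto $\ker(D_0)$. We must show that $Q_\pm\Pi=0$, and we treat the sign $+$. Apply Lemma \ref{l2.2}, for fixed $\om$, to the operators $K_n/(1+\|K_n\|_2)$. Since $\|K_n\|_2$ is bounded in $L^2(\Omega)$, relation \eqref{3.5} gives
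\begin{equation}\label{4.3}
\|\Phi_n\Pi\|\to0\quad\text{in measure on }J\times\Omega .
\end{equation}
Fix $j\ge1$ and let $Z=\{\la\in J\mid j_+(\la)=j\}$. For $\la\in Z$ the infimum in \eqref{3.10} with $k=j$ is zero. Hence, for \emph{every} $n\ge1$,
\[
0\le\bbE\log\|{\wedge^j}\Phi_n\|\le j\,\bbE\log^+\|\Phi_n\|-\bbE\log^+\big(1/s_j(\Phi_n)\big).
\]
By \eqref{3.6}, $\log^+(1/s_j(\Phi_n))$ is bounded in $L^1(Z\times\Omega)$. Combining this with \eqref{4.3},
\[
\|Q_{+,n}\Pi\|\le\|\Phi_n\Pi\|/s_j(\Phi_n)\to0\quad\text{in measure on }Z\times\Omega .
\]
As $Q_{+,n}\to Q_+$ a.e., one concludes that $Q_+\Pi=0$ a.e.\ on $Z\times\Omega$. Where $j_+=0$ there is nothing to prove.
\end{proof}

Theorem \ref{t4.1} allows us to define an inner product on $\cS$ by
\begin{equation}\label{4.4}
\langle u_f,u\rangle=(f,u),\quad f\in\cF,\ u\in\cS .
\end{equation}
It is well defined and positive definite because $D_0=D_0^*\ge0$. No reference point enters \eqref{4.4}, so $U\colon\cS_\om(\la)\to\cS_{T\om}(\la)$ is unitary.

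\begin{theorem}\label{t4.2}
Assume Hypothesis \ref{h3.1}. Then a.e.\ there is a positive definite operator $\beta$ in $\cS$ such that for all $u,v\in\cS$,
\begin{equation}\label{4.5}
\lim_{N\to\infty}N^{-1}(u,\one_{[0,N]}v)=\lim_{N\to\infty}N^{-1}(u,\one_{[-N,0]}v)=\langle u,\beta v\rangle .
\end{equation}
\end{theorem}

\begin{proof}
Fix $\la$ with $m=j_++j_-\ge1$, and choose unitary maps $e_\om\colon\bbC^m\to\cS_\om(\la)$ measurably. Then $Ue_\om=e_{T\om}\sigma(\om)$ with $\sigma(\om)\in\mathrm U(m)$. The invertible map $(\om,w)\mapsto(T\om,\sigma(\om)w)$ of $\Omega\times\mathrm U(m)$ preserves the product of $\bbP$ and Haar measure. Let $M(\om,w)$ be the Gram matrix of the columns of $e_\om w$ in $L^2((0,1);dx;\cH)$. It is integrable by \eqref{4.2} and \eqref{3.6}. Its value at the $n$th iterate is the Gram matrix of the same functions on $(n,n+1)$. The forward and backward Birkhoff averages of $M$ converge a.e.\ to the same limit, which proves \eqref{4.5}.

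Let $d(\om)>0$ be the smallest nonzero eigenvalue of $D_0$. As in \eqref{4.2}, one has $\|\rho_nu\|^2\ge d(T^n\om)\langle u,u\rangle$. In addition,
\[
\sum_{n=0}^N\|\rho_nu\|^2\le c\,\big(\|\one_{[0,N]}u\|^2+\|\rho_0u\|^2+\|\rho_Nu\|^2\big),
\]
and $\|\rho_Nu\|^2=o(N)$. Birkhoff's theorem gives $\bbE(d)\langle u,u\rangle\le c\langle u,\beta u\rangle$.
\end{proof}

In particular, an element of $\cS$ that decays exponentially at one end is zero.

\section{Asymptotics of the Green's Function and Absence of Reflection}\label{s5}

\begin{theorem}\label{t5.1}
Assume Hypothesis \ref{h3.1}. Then a.e.\ there are projections $P_\pm$ in $\cS$, orthogonal with respect to \eqref{4.4}, such that $P_++P_-=I$, $\rank(P_\pm)=j_\pm$, and for all $f\in\cF$ the functions
\[
R^\pm f\mp2i\big[\chi_0^+P_\pm u_f+\chi_0^-P_\mp u_f\big]
\]
decay exponentially at both ends.
\end{theorem}

\begin{proof}
We write ``$v\sim w$ at $\pm\infty$'' if $v-w$ decays exponentially there.

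\emph{Step 1. Existence of asymptotics.} For $u=u_f\in\cS$ and $n\in\bbZ$, put
\[
b_nu=\rho_n\lim_{\ve\downarrow0}C_n\Im(R(\la+i\ve))f\in\cF .
\]
Since $(H-z)\chi_n^+R(z)f=\chi_n^+f+\rho_nC_nR(z)f$, one has
\begin{equation}\label{5.1}
(\chi_n^+u,(H-\la)\phi)=(b_nu,\phi),\quad\phi\in\cD_0 .
\end{equation}
So $b_nu$ depends only on $u$, and does so linearly. By \eqref{3.1} and Lemma \ref{l3.4}\,$(iii)$, $\|\rho_n^{-1}b_nu\|\le e^{o(|n|)}$. As $\cD_0$ is a core, \eqref{5.1} shows that $(\chi_n^+-\chi_0^+)u\in\cD_0$, with image $b_nu-b_0u$ under $H-\la$. This image is orthogonal to $\cS$. Hence $\cJ u=u_{b_nu}$ defines an operator in $\cS$ that does not depend on $n$. By \eqref{3.9} and \eqref{5.1},
\begin{equation}\label{5.2}
R^\pm b_nu-\chi_n^+u\in\cS .
\end{equation}

Suppose that $\cJ u=0$. By Theorem \ref{t4.1}, $R^+b_0u$ decays exponentially at both ends. The solution $R^+b_0u-\chi_0^+u$ then decays at $-\infty$, so it vanishes. Thus $u$ decays at $+\infty$, and $u=0$. Consequently, $\cJ$ is bijective.

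Given $f\in\cF$, choose $u$ with $\cJ u=u_f$. Then $R^+(f-b_0u)$ decays exponentially. By \eqref{5.2}, $R^+f$ is asymptotic at each end to an element of $\cS$. This element is unique and depends only on $u_f$. We have thus obtained linear operators $P_\pm$ in $\cS$ with
\begin{equation}\label{5.3}
R^+f\sim2iP_\pm u_f,\qquad R^-f\sim-2i(I-P_\pm)u_f\quad\text{at }\pm\infty .
\end{equation}
Lemma \ref{l3.4}\,$(iii)$ implies $\rank(P_\pm)\le j_\pm$.

\emph{Step 2. Reciprocity.} Let $n\to+\infty$ in the identity $(b_nu,R^+f)=(R^-b_nu,f)$. By \eqref{5.3}, $\|\rho_n(R^+f-2iP_+u_f)\|$ is exponentially small, so the left-hand side tends to $2i\langle\cJ u,P_+u_f\rangle$. By \eqref{5.2}, and by \eqref{5.3} at $-\infty$,
\[
R^-b_nu=\chi_n^+u-2i(I-P_-)\cJ u .
\]
The right-hand side therefore tends to $2i\langle(I-P_-)\cJ u,u_f\rangle$. Hence
\begin{equation}\label{5.4}
P_-=I-P_+^* .
\end{equation}

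\emph{Step 3. Incoming and outgoing waves are orthogonal in the mean.} We claim that
\begin{equation}\label{5.5}
(I-P_\pm)^*\beta P_\pm=0\quad\text{a.e.},
\end{equation}
and prove this for the sign $+$. Take $J$ and $\varphi$ as in Lemma \ref{l3.3}, and put $L_N=N^{-1/2}\one_{[0,N]}\varphi(H)$. By Hypothesis \ref{h3.1}\,$(iii)$ and Birkhoff's theorem, $\sup_N\|L_N\|_2<\infty$ a.s. Fix such an $\om$ and $f,h\in\cF$. The functions
\[
F_N(z)=\big(L_NR(\bar z)\varphi(H)f,\;L_NR(z)\varphi(H)h\big),\quad\Im(z)>0,
\]
are analytic. They tend to zero pointwise because $\|L_N\|\le N^{-1/2}$.

Transplanted to the unit disk, the $F_N$ form a bounded sequence in the Hardy space $H^{1/4}$. Indeed, if $L_N$ is replaced by an operator $L$ of finite rank, one gets a finite sum of products of two Cauchy transforms of finite measures. Each transform lies in $H^{1/2}$ by Smirnov's theorem \cite{Du70}. By \eqref{2.2} and Cauchy's inequality, the $H^{1/4}$-quasinorm of the sum is at most $c\|L\|_2^2\|f\|\|h\|$. The same estimate for differences permits the passage to the limit $L\to L_N$ in $\cB_2$.

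By \eqref{3.7}, for a.e.\ $\la\in J$,
\[
L_NR(\la\pm i0)\varphi(H)f=N^{-1/2}\one_{[0,N]}\big(R^\pm f-g_\la(H)f\big),
\]
and $g_\la(H)f\in\cK$. Thus \eqref{5.3} and \eqref{4.5} give
\[
\lim_{N\to\infty}F_N(\la+i0)=-4\langle(I-P_+)u_f,\beta P_+u_h\rangle\quad\text{for a.e. }\la\in J .
\]
By Lemma \ref{lA.2} this limit vanishes a.e. Letting $\rho_0^{-1}f$ and $\rho_0^{-1}h$ run through a countable dense subset of $\cK$ proves \eqref{5.5}.

\emph{Step 4. Conclusion.} By \eqref{5.5}, $\beta P_\pm=P_\pm^*\beta P_\pm$ is self-adjoint. In view of \eqref{5.4}, this means that $\beta P_+=P_+^*\beta$ and $\beta P_+^*=P_+\beta$. Therefore
\[
\beta^2P_+=\beta P_+^*\beta=P_+\beta^2 .
\]
Since $\beta>0$, $P_+$ commutes with $\beta$. It follows that $P_+^*=P_+$, and then \eqref{5.5} gives $P_+^2=P_+$. Finally $P_-=I-P_+$, so the two ranks add up to $j_++j_-$. This forces $\rank(P_\pm)=j_\pm$.
\end{proof}

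\begin{remark}\label{r5.2}
If $H$ commutes with a conjugation acting pointwise in $x$, that conjugation interchanges $R^+$ and $R^-$, and hence $\ran(P_+)$ and $\ran(P_-)$. Then $j_+=j_-$ and $m_{ac}=2j_+$, as in \cite{KS88}. For magnetic edge states, $j_+$ and $j_-$ may differ.\hfill$\diamond$
\end{remark}

\section{Local Perturbations and Applications to Schr\"odinger Operators}\label{s6}

\subsection{Local perturbations}
The next proof combines Theorem \ref{t4.1} with the averaging argument of Kotani \cite{Ko86} and Simon and Wolff \cite{SW86}. We use spectral averaging in the following form (cf.\ \cite[Sect.~4]{CH94}): if $W\ge0$ is bounded and $\Delta$ is a Borel set with $|\Delta|=0$, then $E_{H+tW}(\Delta)W^{1/2}=0$ for a.e.\ $t\in\bbR$.

\begin{theorem}\label{t6.1}
Assume Hypothesis \ref{h3.1}. For a.e.\ $\om$ the following holds. Let $W\ge0$ be such that $W^{1/2}=\rho_0X$ with $X$ bounded, $W^{1/2}R(i)$ is compact, and $\ran(W)$ is cyclic for $H_\om$. Then for a.e.\ $t\in\bbR$, $H_\om+tW$ has no singular continuous spectrum in $\Lambda$, and all its eigenfunctions with eigenvalue in $\Lambda$ decay exponentially.
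\end{theorem}

\begin{proof}
Fix $\om$ such that Theorem \ref{t4.1} holds for all $\la$ in a Borel set $G\subseteq\Lambda$ of full measure. The range of $W$ is also cyclic for $H+tW$. By spectral averaging, $E_{H+tW}(\Lambda\setminus G)=0$ for a.e.\ $t$. Fix such a $t\ne0$.

The operator $M(z)=X^*\Gamma_0(z)X$ is compact and has a norm limit at each $\la\in G$. One has
\[
W^{1/2}(H+tW-z)^{-1}W^{1/2}=(I+tM(z))^{-1}M(z).
\]
At points $\la\in G$ where $I+tM(\la+i0)$ is invertible, this has a finite limit. By de la Vall\'ee Poussin's theorem and cyclicity, these points carry no singular spectrum.

At any other $\la\in G$ there is $h\ne0$ with $h=-tM(\la+i0)h$. Put $f=W^{1/2}h$ and $v=R^+f$. Then $(f,v)=-t^{-1}\|h\|^2$ is real and nonzero, so $v\ne0$ decays exponentially by Theorem \ref{t4.1}. By \eqref{3.9}, $v\in\dom(H)$ and $(H-\la)v=f=-tWv$. Thus $\la$ is an eigenvalue of $H+tW$. There are only countably many of these, so singular continuous spectrum is absent.

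Finally, let $(H+tW)\psi=\la\psi$ with $\psi\ne0$ and $\la\in\Lambda$. Then $\la\in G$. As $\Gamma_0(\la+i0)$ exists, $\la$ is not an eigenvalue of $H$. Hence $\psi=R^+f$ with $f=-tW\psi$. Since $(f,\psi)$ is real, Theorem \ref{t4.1} applies once more.
\end{proof}

The exceptional set of $t$ is needed already for $\dim(\cH)=1$, see \cite{DMS94}.

\subsection{Unbounded operator-valued potentials}
We begin with a criterion for Hypothesis \ref{h3.1}\,$(iii)$. For bounded covariant families $S_\om\ge0$ put $\mathcal T(S)=\bbE\tr(\one_{[0,1]}S\one_{[0,1]})$. Stationarity gives $\mathcal T(X^*X)=\mathcal T(XX^*)$ for covariant $X$, since both sides equal $\sum_n\bbE\|\one_{[n,n+1]}X\one_{[0,1]}\|_2^2$. Therefore, if $(u,Su)\ge\|u\|^2$ for all $u\in\ran(E(J))$, then
\begin{equation}\label{6.1}
\mathcal T(E(J))\le\mathcal T(E(J)SE(J))=\mathcal T\big(S^{1/2}E(J)S^{1/2}\big)\le\mathcal T(S).
\end{equation}

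\begin{theorem}\label{t6.2}
Let $A\ge0$ be self-adjoint with compact resolvent in $\cH$. Let $V_\om(x)$ be symmetric forms on $\dom(A^{1/2})$, weakly measurable in $(\om,x)$, that satisfy \eqref{1.2} and $V_{T\om}(x)=V_\om(x+1)$. Then the form realizations $H_\om$ of \eqref{1.1} satisfy Hypothesis \ref{h3.1} with $\Lambda=\bbR$ and any $a>0$. Theorem \ref{t6.1} applies, for instance, with $W=e^{-2a|x|}I_{\cH}$.
\end{theorem}

\begin{proof}
By \eqref{1.2} the form is closed and bounded below on $W^{1,2}(\bbR;dx;\cH)\cap L^2(\bbR;dx;\dom(A^{1/2}))$. Integration by parts shows that $\chi$ preserves $\dom(H)$, with $[H,\chi]u=-2\chi'u'-\chi''u$. For a real $\eta\in C_0^\infty(\bbR)$ equal to $1$ on $[0,1]$,
\[
\Re(\eta^2u,Hu)\ge\|(\eta u)'\|^2-c_2\|\eta u\|^2-\|\eta'u\|^2 .
\]
This proves item $(ii)$. Unit vectors $u\in\ran(E(J))$ satisfy $\|u'\|+\|A^{1/2}u\|\le c$. Let $Q$ be the product of $E_A([0,N])$ and the operator of averaging over the intervals $[k/N,(k+1)/N)$, $k\in\bbZ$. Poincar\'e's inequality gives $\|u-Qu\|^2\le c/N$. For a large integer $N$, \eqref{6.1} applies with $S=2Q$, and $\mathcal T(Q)=N\rank(E_A([0,N]))<\infty$. The same approximation shows that $\rho_0R(i)$ is compact.
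\end{proof}

\subsection{Waveguides and edge states}
Let $Y\subseteq\bbR^{d-1}$ be open and connected, and let $\cH=L^2(Y;d^{d-1}y)$. Consider
\begin{equation}\label{6.2}
H_\om=(-i\nabla-\mathbf a_\om)^2+V_\om\quad\text{in }L^2(\bbR\times Y),
\end{equation}
with Dirichlet boundary conditions. The coefficients are real, measurable in $\om$, and covariant under $x\mapsto x+1$. We assume that $V_\om$ is locally bounded and $V_\om\ge-c$. We also assume that $\mathbf a_\om$ is $C^1$ and bounded on each set $\{|y|\le r\}$, uniformly in $\om$.

Call $\la$ \emph{transversally confined} if there are $r,\delta>0$ such that $\|(H_\om-\la)u\|\ge\delta\|u\|$ for a.e.\ $\om$ and all $u\in\dom(H_\om)$ that vanish for $|y|<r$. Every $\la$ has this property if $Y$ is bounded, or if $V_\om\to\infty$ uniformly as $|y|\to\infty$. If $H_\om$ is the restriction of an operator in $\bbR^2$ to a half-plane, then every $\la$ in an almost sure gap of the latter has this property.

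\begin{theorem}\label{t6.3}
Suppose that all $\la\in\Lambda$ are transversally confined. Then \eqref{6.2} satisfies Hypothesis \ref{h3.1}. Theorem \ref{t6.1} applies with every bounded, compactly supported function $W\ge0$ that is positive on a nonempty open subset of $\bbR\times Y$.
\end{theorem}

\begin{proof}
Item $(ii)$ follows as in Theorem \ref{t6.2}, with covariant derivatives. For item $(iii)$ it suffices to treat $J=[\la-\delta/4,\la+\delta/4]$ for each $\la\in\Lambda$. Let $u\in\ran(E(J))$, $\|u\|=1$. Let $\zeta(y)=\chi(|y|/\ell-1)$ with $\ell\ge r$ large. Then
\[
\delta\|\zeta u\|\le\|(H-\la)\zeta u\|\le\delta/4+c/\ell\le\delta/2 .
\]
So $w=(1-\zeta)u$, extended by zero to $\bbR^d$, satisfies $\|w\|\ge1/2$. Also $\|\nabla w\|\le c$, because $\mathbf a_\om$ is bounded for $|y|\le2\ell$. Let $Q$ average over the cubes of the lattice $N^{-1}\bbZ^d$. For large $N$, Poincar\'e's inequality gives $\|Qw\|\ge1/4$. Thus \eqref{6.1} applies to the compression $S$ of $16(1-\zeta)Q(1-\zeta)$ to $\cK$, and $\one_{[0,1]}S$ has finite rank.

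Compactness of $W^{1/2}R(i)$ is Rellich's theorem. Cyclicity is the counterpart of the complete non-self-adjointness in \cite{BR16}, \cite{GNWZ19}. Let $f$ be orthogonal to the reducing subspace generated by $\ran(W)$, and let $\Delta$ be a bounded interval. The function $\psi(s)=\cosh\big(s(H+c)^{1/2}\big)E(\Delta)f$ solves the elliptic equation $\partial_s^2\psi=(H+c)\psi$ in $\bbR^2\times Y$. It vanishes wherever $W>0$. By unique continuation \cite[Sect.~17.2]{Ho85}, $\psi=0$. Hence $f=0$.
\end{proof}

\begin{corollary}\label{c6.4}
In Theorem \ref{t6.3}, suppose that $V_\om=\widetilde V_\om+\xi(\om)W$, with $W$ as there. Suppose also that the conditional distribution of $\xi$, given $\widetilde V_\om$ and $\mathbf a_\om$, is absolutely continuous. Then $H_\om$ almost surely has no singular continuous spectrum in $\Lambda$.
\end{corollary}

\begin{proof}
By Theorem \ref{t6.1}, for almost every $(\widetilde V_\om,\mathbf a_\om)$ the assertion holds for Lebesgue a.e.\ value of $\xi$. Now integrate with respect to the conditional distribution.
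\end{proof}

For example, the half-plane Landau operator with a bounded alloy-type potential, whose single-site profile is such a $W$ and whose i.i.d.\ couplings have a density, has no singular continuous spectrum in any bulk gap. No weak disorder condition is needed beyond the existence of the gap. For weak disorder, positive commutator methods give purely absolutely continuous edge spectrum \cite{FGW00}. Lower bounds on $m_{ac}$ in terms of the Hall conductance are proved in \cite{BY26}, \cite{BW22}.

\begin{remark}\label{r6.5}
Hypothesis \ref{h3.1}\,$(iii)$ cannot be omitted, even for bounded potentials. Let $h_\om=-d^2/dx^2+v_\om$ be a scalar ergodic operator with bounded potential and no absolutely continuous spectrum. In $\cH=L^2((0,1);dy)$ let $V_\om(x)$ be multiplication by $v_\om(x)+y$. The spectral measures of product vectors are convolutions with an absolutely continuous measure, so $H_\om$ is purely absolutely continuous. On the other hand, an element of $\cS_\om(\la)$ yields, for a.e.\ $y$, a subexponential solution for $h_\om$ at energy $\la-y$. Theorem \ref{t4.1}, applied to $h_\om$, shows that almost surely $\cS_\om(\la)=\{0\}$ for all $\la$.\hfill$\diamond$
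\end{remark}

\appendix
\section{Two Facts on Operator Products and Hardy Spaces}\label{sA}

The first lemma is the basic step in Raghunathan's proof of the multiplicative ergodic theorem \cite{Ra79}; see \cite{Ru82} for Hilbert spaces.

\begin{lemma}\label{lA.1}
Let $T_{n+1}=A_nT_n$ be bounded operators with $\|A_n\|\le e^{o(n)}$. Suppose that $s_k(T_n)=e^{o(n)}$ for $k\le j$, and that $s_{j+1}(T_n)\le e^{-\gamma n}$ for some $\gamma>0$ and all large $n$. Then the spectral projections $Q_n$ of $|T_n|$ for the $j$ largest singular values converge in norm to a projection $Q$ of rank $j$, and $\|T_n(I-Q)\|\le e^{-\gamma n+o(n)}$.
\end{lemma}

\begin{proof}
We may assume $j\ge1$. For large $n$, the projections $Q_n$ and $Q_{n+1}$ have the same finite rank, so
\[
\|Q_{n+1}-Q_n\|=\|Q_{n+1}(I-Q_n)\|\le\frac{\|T_{n+1}(I-Q_n)\|}{s_j(T_{n+1})}\le e^{-\gamma n+o(n)} .
\]
Hence $\|Q_n-Q\|\le e^{-\gamma n+o(n)}$, and $\|T_n(I-Q)\|\le e^{-\gamma n}+\|T_n\|\|Q_n-Q\|$.
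\end{proof}

The second lemma is a special case of the Khinchin--Ostrowski theorem.

\begin{lemma}\label{lA.2}
Let $p>0$, and let $F_N$ be a bounded sequence in the Hardy space $H^p$ of the unit disk that tends to zero pointwise in the disk. If the boundary values converge to a finite limit $F$ on a measurable subset $Z$ of the circle, then $F=0$ a.e.\ on $Z$.
\end{lemma}

\begin{proof}
By Egorov's theorem we may assume that $F$ is bounded and that the convergence is uniform on $Z$. For $L>0$ let $O_N$ be the outer function with boundary modulus $\min(1,L/|F_N|)$ and $O_N(0)>0$. With normalized arc length $d\mu$,
\[
\int d\mu\,|1-O_N|^2\le2(1-O_N(0))\le2\int d\mu\,\log^+(|F_N|/L)\le cL^{-p}.
\]
The functions $O_NF_N$ are bounded by $L$ in the disk \cite{Du70} and tend to zero there. So their boundary values tend to zero weakly in $L^2$. Consequently,
\[
\int_Zd\mu\,|F|^2=\lim_{N\to\infty}\int_Zd\mu\,\overline F\,(1-O_N)F_N\le cL^{-p/2}.
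\]
Now let $L\to\infty$.
\end{proof}

\end{document}
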